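\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Leb}{\operatorname{Leb}}

\begin{document}
\title[Kingman's Bound for Many-Server Queues]{Kingman's Bound for Many-Server
Queues with Poisson Arrivals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It has been conjectured that the mean number of waiting customers in a stable
M/G/$k$ queue is at most $(1+c^{2})/(2(1-\rho))$, where $\rho$ is the load and
$c$ is the coefficient of variation of the service times. We prove this
inequality, with its exact constant, for every load and every service law of
finite variance, provided that $k$ exceeds an absolute constant. We also prove
it for every $k$ when $\rho\geq1-2/k$. It therefore holds for all M/G/$k$
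queues whose load exceeds an absolute constant $\rho_{0}<1$.
\end{abstract}
\maketitle

\section{Introduction}

We establish Kingman's bound, with no loss in the constant, for all M/G/$k$
queues that have sufficiently many servers or a sufficiently high load. The
thresholds do not depend on the service distribution.

In an M/G/$k$ queue, customers arrive according to a Poisson process of rate
$\lambda$ and are served first come, first served (FCFS) by $k$ identical
servers. Their service times are independent copies of a random variable $S$.
We write $\rho=\lambda E[S]/k<1$ for the load, $c^{2}=\operatorname{Var}
(S)/E[S]^{2}$, and $Q$ for the steady-state number of customers who are waiting
to enter service. The inequality in question is
\begin{equation}
E[Q]\leq\frac{1+c^{2}}{2(1-\rho)}. \label{Kingman}
\end{equation}
For $k=1$ it follows from the Pollaczek--Khinchine formula, and the version for
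renewal arrivals is due to \cite{Kingman62}. The constant cannot be lowered for
any $k$, because the ratio of the two sides tends to one as $\rho\rightarrow1$.

Whether the bound survives for $k>1$ is an old question. Daley conjectured that
it does; see \cite{Daley} and the historical account in \cite{LiGoldberg}. For
Poisson arrivals the conjecture is put forward again in \cite{LiGoldberg}, and
it is the motivation for \cite{Hong}. The classical two-moment bound in
\cite{Kingman70} is of order $k/(1-\rho)$. Moreover, two moments do not
determine $E[Q]$ even approximately when $k>1$, as shown in \cite{Gupta}.

The results nearest to ours are those of \cite{LiGoldberg} and \cite{Hong}. The
authors of \cite{LiGoldberg} obtain the first general bound of order
$1/(1-\rho)$ that is uniform in $k$. It requires a moment of order
$2+\varepsilon$, and its constant exceeds $10^{21}$. In \cite{Hong} it is shown
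that $E[Q]\leq R_{\max}/(1-\rho)$, where $R_{\max}=\sup_{t}E[S-t\,|\,S\geq
t]/E[S]$. This constant is never smaller than $(1+c^{2})/2$, and it is infinite
unless the tail of $S$ decays at least exponentially. Both papers also treat
renewal arrivals, which we do not.

We prove (\ref{Kingman}) for all $k\geq k_{0}$, where $k_{0}$ is an absolute
constant. For every $k$ we also prove that
\begin{equation}
E[Q]\leq\frac{1+c^{2}}{2}\left(  \frac{1}{1-\rho}+k(1-\rho)-2\right)  ,
\label{Explicit}
\end{equation}
with equality when $k=1$. We do not obtain the conjecture in full: the cases
with $5\leq k<k_{0}$ and $k^{-1/2}<\rho<1-2/k$ remain open, and the value of
$k_{0}$ that our proof gives is very large.

The main obstacle is that $E[Q]$ depends on how much work is still in service
at the times when some server is idle. These times are selected by the history
of the queue, so the residual service times seen there are biased. Since
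(\ref{Kingman}) is tight in heavy traffic, the bias cannot be estimated merely
up to a constant factor.

We approach the problem with the dominating systems that \cite{BlanchetChen},
building on \cite{Chang}, use for perfect sampling of generalized Jackson
networks. That paper reduces the capacity slightly, sends servers on vacation
instead of letting them idle, and compares the result with autonomous queues
driven by independent renewal processes. All three devices appear below. In
\cite{BlanchetChen}, as in \cite{GG,LiGoldberg,Hong}, a vacation is distributed
as a service time. We give it instead a tilted \emph{equilibrium} distribution,
which makes the vacation system explicitly solvable. We then compare it with
the original queue at equal amounts of lost capacity, and not at equal times.
The vacation lengths are independent of the original queue, so they sample its
idle time without bias. This yields (\ref{Explicit}). The other two devices
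remove the term $k(1-\rho)-2$.

Section 2 describes the model and the workload identity that we use. Section 3
builds the dominating systems and proves the comparison results. The main
result is stated in Section 4, and its two principal steps are carried out in
Section 5. The Appendix contains the remaining proofs.

\section{An Introduction to the M/G/$k$ Queue and its Workload}

\subsection{Description of the Queue\label{SecModel}}

We denote the queue by $\mathcal{N}$ and impose the following conditions.

\textbf{Assumptions:}

\begin{enumerate}[1.]
\item The service times are strictly positive and $E[S^{2}]<\infty$.

\item The load satisfies $\rho<1$.
\end{enumerate}

Put $b=E[S]$, $a=\lambda b$ and $m=k-a$, so that $m$ is the spare capacity. Let
$Y$ have the equilibrium density $P(S>y)/b$.

The state of $\mathcal{N}$ is the workload vector $\bx\in\lbrack0,\infty)^{k}$,
considered up to permutation. Positive coordinates decrease at unit rate, and
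an arrival adds its service time to a smallest coordinate. We write $V$ for the
sum of the coordinates, $I$ for the number of zero coordinates (idle servers),
and $W$ for the smallest coordinate (the waiting time). Symbols without a time
argument refer to the steady state. We use the following classical facts; see
\cite{KW55,KW56} and \cite[Chapter XII]{Asmussen}.

\begin{itemize}
\item \textit{Monotonicity}: The sorted workload vector is non-decreasing in
the initial state, in each service time, and under the addition of customers.
Starting times of service are non-decreasing in the arrival times.

\item \textit{Regeneration}: The queue regenerates when it empties, and the
cycles have finite mean. If $S$ is bounded, $V$ has moments of all orders.

\item \textit{Little's law}: $Q$ is distributed as the number of points of an
independent rate $\lambda$ Poisson process in $[0,W]$; see \cite{HajiNewell}.
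In particular $bE[Q]=aE[W]$.
\end{itemize}

The stationary waiting time is the supremum of the waiting times in queues
started empty further and further in the past. Hence the mean wait for service
times $\min(S,n)$ increases to $E[W]$ as $n\rightarrow\infty$. All our bounds
are continuous in the first two moments of $S$, so \emph{we may assume that
$S\leq s_{\max}<\infty$}. None of our final constants depends on $s_{\max}$.

We also choose the unit of time so that
\[
E[Y]=1,\quad\text{that is,}\quad E[S^{2}]=2b.
\]
Then $1/b=(1+c^{2})/2$, so $b\leq2$, and (\ref{Kingman}) becomes
$bE[Q]\leq k/m$.

Asymptotic notation refers to $k\rightarrow\infty$ and is uniform in $\lambda$
and in the law of $S$, within the stated range of $m$. We write $L=\log k$, and
we call a quantity \emph{negligible} if it is $O(k^{-C})$ for every $C$.

\subsection{Elements of Work Decomposition}

Since $E[I]=m$, the number
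\[
z=E[VI]/m
\]
is the mean workload per unit of idle time. The identity in the next lemma is a
standard work decomposition; compare \cite{Brumelle,Boxma}.

\begin{lem}
\label{LemWork}We have
\begin{equation}
bE[Q]=\frac{a}{m}-a+z,\qquad P(Q>0)\leq\frac{a}{a+m^{2}}. \label{Work}
\end{equation}
\end{lem}

\begin{proof}
The mean work of the waiting customers is $bE[Q]$, and the mean residual work
in service is $\lambda E[S^{2}]/2=a$. Thus $E[V]=bE[Q]+a$. The mean rates of
decrease and increase of $V^{2}$ agree, so
\[
2E[V(k-I)]=\lambda(2bE[V]+E[S^{2}]).
\]
This gives $E[V]=a/m+z$, and the identity follows.

The number in system is at least the number $\Pi$ in the infinite-server queue
with the same input, and $\Pi$ is Poisson with mean $a$. So $E[I^{2}]\leq
E[(k-\Pi)^{2}]=a+m^{2}$. The Cauchy--Schwarz inequality now gives
$P(I>0)\geq m^{2}/(a+m^{2})$.
\end{proof}

For a queue started at time $0$, let
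\[
J(t)=\int_{0}^{t}I(s)\,ds,\qquad T_{\ell}=\inf\{t:J(t)>\ell\}.
\]
If $\Xi(t)$ denotes the work that arrives in $(0,t]$ minus $kt$, then
\begin{equation}
V(t)=V(0)+\Xi(t)+J(t). \label{Balance}
\end{equation}
By Wald's identity, $E[\Xi(\tau)]=-mE[\tau]$ for integrable stopping times
$\tau$. Taking $\tau=\min(T_{\ell},t)$, using $V\geq0$, and letting
$t\rightarrow\infty$, we obtain
\begin{equation}
mE[T_{\ell}]\leq E[V(0)]+\ell. \label{Tfinite}
\end{equation}
We write $T_{\ell}^{\ast}$ for $T_{\ell}$ when the initial coordinates are $k$
independent copies of $Y$.

\section{Construction of the Dominating Systems}

\subsection{Auxiliary Schedules}

Fix an initial state $\bx$, and regard $x_{i}$ as the time at which server $i$
first becomes available to customers who arrive after time $0$. A \emph{blind
schedule} serves these customers without preemption, in any order, and may
leave servers idle. Its decisions may use $\bx$, the arrival times, and the
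service times of the customers already started, but no other service times. The
following argument goes back to \cite{Wolff}.

\begin{lem}
\label{LemBlind}At any fixed time, the number of these customers who are
waiting is stochastically smaller under FCFS than under any blind schedule.
\end{lem}

\begin{proof}
Under either rule the service times, listed in order of starting, are i.i.d.\
and independent of $\bx$ and of the arrival times $t_{1}<t_{2}<\cdots$. So we
may use one list $S_{1},S_{2},\ldots$ for both. Let $\beta_{n}$ and
$\beta_{n}^{\prime}$ be the $n$-th starting times under FCFS and under the
schedule. Then $\beta_{n}$ is the first $t\geq t_{n}$ at which fewer than $k$
of the numbers $x_{1},\ldots,x_{k}$ and $\beta_{j}+S_{j}$, $j<n$, exceed $t$.
The time $t=\beta_{n}^{\prime}$ has this property with $\beta_{j}^{\prime}$ in
place of $\beta_{j}$. By induction, $\beta_{n}\leq\beta_{n}^{\prime}$.
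\end{proof}

\subsection{The System with Equilibrium Vacations\label{SecVac}}

For $\eta>0$ define
\[
\varphi=E[e^{\eta S}],\qquad q=\frac{\lambda(\varphi-1)}{k\eta},\qquad
\gamma(y)=\frac{\eta}{\varphi-1}E[e^{\eta(S-y)};S>y].
\]
The function $\gamma$ is a probability density on $[0,s_{\max}]$. As
$\eta\downarrow0$ it converges uniformly to the density of $Y$, and
$q\rightarrow\rho$. Let $\xi_{1},\ldots,\xi_{k}$ have density $\gamma$, let
$U$ be exponential with rate $k\eta$, and let all of them be independent. With
$\one$ denoting the vector of ones, put
\[
\bx^{0}=(0,\xi_{2},\ldots,\xi_{k}),\qquad\bx^{1}=(\xi_{1},\xi_{2},\ldots
,\xi_{k}),\qquad\bx^{U}=\bx^{0}+U\one.
\]
Tilted product laws of this kind are known to describe multi-server queues
asymptotically when the queue is long; see \cite{Takahashi}. We need an exact
identity that also accounts for the boundary.

For a symmetric function $f$, let $\mathcal{A}f(\bx)$ be the expected value of
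$f$ after an arrival in state $\bx$. On states with positive coordinates the
generator of $\mathcal{N}$ is
\[
\mathcal{L}f=-\partial f+\lambda(\mathcal{A}f-f),
\]
where $\partial$ is the derivative in the direction $\one$. The next lemma is
proved in the Appendix.

\begin{lem}
\label{LemProduct}Let $f$ be bounded, measurable, symmetric, and uniformly
Lipschitz in the direction $\one$. Then
\begin{equation}
\frac{1}{k\eta}E[\mathcal{L}f(\bx^{U})]=E[f(\bx^{0})]-qE[f(\bx^{1}
)]-(1-q)E[f(\bx^{U})]. \label{Product}
\end{equation}
\end{lem}

Suppose that $q<1$. Let $Y_{1},Y_{2},\ldots$ have density $\gamma$, and let
$P(K=n)=(1-q)q^{n}$ for $n\geq0$. These variables are independent of each other
and of everything else. The vacation system $\mathcal{N}^{+}$ starts from
$\bx^{U}$. Let $\sigma_{0}$ be the first time at which one of its coordinates
is zero. For $n<K$, that coordinate is raised to $Y_{n+1}$ at time
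$\sigma_{n}$, which means that the server takes a vacation, and $\sigma_{n+1}$
is the next time at which a coordinate is zero. In all other respects
$\mathcal{N}^{+}$ evolves like $\mathcal{N}$.

\begin{lem}
\label{LemExit}The state of $\mathcal{N}^{+}$ at time $\sigma_{K}$ is
distributed as $\bx^{0}$.
\end{lem}

\begin{proof}
Let $g$ be bounded, measurable and symmetric. Let $f(\bx)$ be the expected
value of $g$ at the first time a coordinate is zero, starting from $\bx$. This
time is finite by (\ref{Tfinite}). Conditioning on the first arrival shows that
$f$ is Lipschitz in the direction $\one$ and that $\mathcal{L}f=0$ almost
everywhere along each line in that direction. Also $f(\bx^{0})=g(\bx^{0})$.

Write $\nu$ for the law of $\bx^{0}$ and $\nu_{0}$ for the law of the state at
$\sigma_{0}$. Let $\mathcal{G}$ be the kernel that inserts one vacation and
then runs the system until a coordinate is zero. Then (\ref{Product}) says that
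$\nu=q\nu\mathcal{G}+(1-q)\nu_{0}$. Iterating, we get $\nu=\sum_{n\geq
0}(1-q)q^{n}\nu_{0}\mathcal{G}^{n}$, which is the claim.
\end{proof}

\subsection{The System of Autonomous Servers}

Let $A(\cdot)$ be the arrival process. Let $N_{1}(\cdot),\ldots,N_{k}(\cdot)$
be stationary renewal processes with gaps distributed as $S$, independent of
each other and of $A(\cdot)$. They count the completions of servers that never
stop. Put
\[
N(t)=\sum_{i=1}^{k}N_{i}(t),\qquad X(t)=b(A(t)-N(t)).
\]
The process $X(\cdot)$ has stationary increments, their law is invariant under
time reversal, and $E[X(t)]=-mt$. The comparison theorem of \cite{GG} states
that
\begin{equation}
P(bQ>x)\leq P\Big(\sup_{t\geq0}X(t)>x\Big)\quad\text{for all }x>0. \label{GG}
\end{equation}
We need two estimates that are uniform in the service law. They are proved in
the Appendix. Set
\[
H=k^{4},\qquad\delta=L^{-6},\qquad h=\sqrt{k}\,L^{-2}.
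\]

\begin{lem}
\label{LemAuto}Suppose that $m\geq2$.

i) We have $bE[Q]\leq E[\max_{0\leq t\leq H}X(t)]+o(1)$ and $E[(bQ-k^{6}
)^{+}]=o(1)$.

ii) Let $\mathcal{E}$ be the event that $X(t)-X(s)\leq h$ whenever $0\leq s\leq
t\leq H$ and $t-s\leq2\delta$. Then $P(\mathcal{E}^{c})$ is negligible.
\end{lem}

\subsection{Coupling and Comparison Results}

The following theorem collects what the vacation system says about
$\mathcal{N}$. For $k=1$, part i) is the exponential bound in
\cite{Kingman70}. Part i) does not use the normalization $E[Y]=1$.

\begin{thm}
\label{ThmComp}For every $k$ the following statements hold.

i) If $\eta>0$ and $\lambda(E[e^{\eta S}]-1)\leq k\eta$, then $P(W>w)\leq
e^{-k\eta w}$ for all $w\geq0$.

ii) $z\leq k-1$.

iii) $z\leq k+\ell-mE[T_{\ell}^{\ast}]$ for every $\ell\geq0$.
\end{thm}

\begin{proof}
i) Let $g(\bx)$ be the indicator of $\{\min_{i}x_{i}>w\}$. For $s>0$ put
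\[
f(\bx)=\int_{0}^{\infty}e^{-st}P_{\bx}(W(t)>w)\,dt.
\]
This function is bounded and non-decreasing. Conditioning on the first arrival
shows that it is Lipschitz in the direction $\one$ and that
$\mathcal{L}f=sf-g$. Since $q\leq1$, and since $\bx^{0}$ lies below both
$\bx^{1}$ and $\bx^{U}$, the right side of (\ref{Product}) is non-positive.
Hence
\[
E[sf(\bx^{U})]\leq E[g(\bx^{U})]=e^{-k\eta w}.
\]
As $s\downarrow0$, the function $sf$ converges boundedly to $P(W>w)$ by
regeneration.

ii) Take $\eta$ so small that $q<1$. Start $\mathcal{N}$ empty, and feed
$\mathcal{N}$ and $\mathcal{N}^{+}$ with the same customers. The total extra
work given to $\mathcal{N}^{+}$ is
\[
\Lambda=kU+\xi_{2}+\cdots+\xi_{k}+Y_{1}+\cdots+Y_{K}.
\]
The times at which this work is inserted depend on the customers, but
\emph{the amount $\Lambda$ is independent of $\mathcal{N}$}. We place $U$, $K$
and all the $\xi_{i}$ and $Y_{n}$ in the initial $\sigma$-field. Quantities
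that belong to $\mathcal{N}^{+}$ carry a superscript $+$.

By monotonicity $V(t)\leq V^{+}(t)\leq\Lambda+\Xi(t)+J^{+}(t)$. So
(\ref{Balance}) gives
\begin{equation}
J(t)\leq\Lambda+J^{+}(t)\quad\text{for all }t\geq0. \label{Level}
\end{equation}
Since $J^{+}(\sigma_{K})=0$, it follows that $T_{\Lambda}\geq\sigma_{K}$. Both
times are integrable by (\ref{Tfinite}). Wald's identity and Lemma
\ref{LemExit} yield
\begin{equation}
E[V(T_{\Lambda})]=E[\Lambda]-mE[T_{\Lambda}]\leq E[\Lambda]-mE[\sigma
_{K}]=E[V^{+}(\sigma_{K})]=(k-1)E[\xi_{1}]. \label{Key}
\end{equation}

We now let $\eta\downarrow0$, keeping the queue fixed. The right side of
(\ref{Key}) tends to $k-1$. By independence, the left side equals
$E[v(\Lambda)]$, where $v(u)=E[V(T_{u})]$. Two coordinates of $\mathcal{N}$
never differ by more than $s_{\max}$, and one of them is zero at time $T_{u}$,
so $V(T_{u})\leq ks_{\max}$. By a change of variables and regeneration,
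\[
\frac{1}{u}\int_{0}^{u}V(T_{r})\,dr=\frac{\int_{0}^{T_{u}}V(t)I(t)\,dt}
{\int_{0}^{T_{u}}I(t)\,dt}\longrightarrow z\quad\text{a.s. as }u\rightarrow
\infty.
\]
Thus $v$ is bounded and has Ces\`{a}ro limit $z$, and therefore Abel limit $z$.
As $kU$ is exponential with rate $\eta$, this means that $E[v(kU)]\rightarrow
z$. The remainder $\Lambda-kU$ is independent of $U$, and its mean stays
bounded because $q\rightarrow\rho<1$. So the laws of $\Lambda$ and $kU$ are
within $\eta E[\Lambda-kU]\rightarrow0$ in total variation. Hence
$E[v(\Lambda)]\rightarrow z$, which proves ii).

iii) Give $\mathcal{N}^{+}$ one further vacation $Y_{K+1}$ at time
$\sigma_{K}$, and include it in $\Lambda$. From then on $\mathcal{N}^{+}$ is an
ordinary M/G/$k$ queue whose initial state is distributed as $\bx^{1}$. Let
$\widehat{T}_{\ell}$ be the additional time it takes for its idle time to
exceed $\ell$. By (\ref{Level}), $T_{\Lambda+\ell}\geq\sigma_{K}+\widehat
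{T}_{\ell}$, and the computation in (\ref{Key}) becomes
\[
E[v(\Lambda+\ell)]\leq kE[\xi_{1}]+\ell-mE[\widehat{T}_{\ell}].
\]
As $\eta\downarrow0$ the left side tends to $z$, as before. The law of
$\bx^{1}$ converges in total variation to that of $k$ independent copies of
$Y$. By (\ref{Tfinite}), $E_{\bx}[T_{\ell}]$ is bounded on $[0,s_{\max}]^{k}$.
Hence $E[\widehat{T}_{\ell}]\rightarrow E[T_{\ell}^{\ast}]$.
\end{proof}

\section{Our Main Result}

\begin{thm}
\label{ThmMain}There is an absolute constant $k_{0}$ such that the following
statements hold for every M/G/$k$ queue satisfying Assumptions 1 and 2.

i) Inequality (\ref{Explicit}) holds. In particular, (\ref{Kingman}) holds if
$\rho\geq1-2/k$.

ii) If $k\geq k_{0}$, then (\ref{Kingman}) holds. If in addition $1/2<\rho
\leq1-2/k$, then
\begin{equation}
E[Q]\leq\frac{\rho^{2}(1+c^{2})}{2(1-\rho)}. \label{PK}
\end{equation}

iii) Inequality (\ref{Kingman}) holds, for every $k$, if $\rho\geq1-2/k_{0}$ or
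$\rho\leq k^{-1/2}$. It holds at every load if $k\leq4$.
\end{thm}

The right side of (\ref{PK}) is the mean queue length at a single server of
speed $k$. So, in that range, customers wait no longer on average at $k$ slow
servers than at one fast server. In our units (\ref{PK}) reads $bE[Q]\leq
\rho^{2}k/m$.

Part i) follows at once from Lemma \ref{LemWork} and Theorem \ref{ThmComp}. For
part ii) we distinguish two ranges of the spare capacity.

\begin{prop}
\label{PropFew}If $k$ is large and $2\leq m\leq\sqrt{k}\,L^{-5}$, then
$bE[Q]\leq\rho^{2}k/m$.
\end{prop}

\begin{prop}
\label{PropMany}If $\sqrt{k}\,L^{-5}\leq m\leq k^{3/4}$ and $p=a/(a+m^{2})$,
then
\[
bE[Q]\leq\big(1+O(k^{-1/40})\big)\,\frac{k}{m}\,p\Big(1+\log\frac{1}
{p}\Big)+o(1).
\]
\end{prop}

We prove both propositions in Section 5 and assemble the proof of Theorem
\ref{ThmMain} in Section \ref{SecProofMain}.

\section{Execution of the Two Main Steps}

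\subsection{Small Spare Capacity: Long Queues Delay Idleness}

The idea is that a large mean queue forces $X(\cdot)$ to have many times after
which it hardly returns below its current level. By stationarity, a queue
started from equilibrium residuals then needs a long time to accumulate
idleness, and part iii) of Theorem \ref{ThmComp} makes $z$ small. Counting
records in order to estimate persistence probabilities is a known device for
processes with stationary increments; see \cite{AGP}. We use a version for
occupation times.

\textit{Proof of Proposition \ref{PropFew}}: Suppose, to the contrary, that
$bE[Q]>\rho^{2}k/m$. Then $bE[Q]>k/(2m)$ for large $k$. Define
\[
B(t)=\Leb\{s\in\lbrack0,t]:X(s)<0\}.
\]

\textit{Step 1: Counting records.} Put $R=X(H)-\min_{[0,H]}X$ and
\[
G=\big\{s\in\lbrack0,H]:\Leb\{t\in\lbrack s,H]:X(t)<X(s)\}\leq\delta\big\}.
\]
We claim that, on the event $\mathcal{E}$ of Lemma \ref{LemAuto},
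\begin{equation}
\delta(R-2h)\leq h\Leb(G). \label{Records}
\end{equation}
For a level $y$ with $\min_{[0,H]}X+h<y<X(H)-h$, let
\[
G_{y}=\big\{s\in\lbrack0,H]:X(s)<y\text{ and }\Leb\{t\in\lbrack
s,H]:X(t)<y\}\leq\delta\big\}.
\]
Clearly $G_{y}\subset G$. On $\mathcal{E}$, every $s$ with $X(s)<y$ satisfies
$s+2\delta<H$, because $X(H)-X(s)>h$. In particular this holds at a minimum
point of $X$, and after that point $X$ stays below $y$ for $2\delta$ units of
time. So the total time below $y$ exceeds $\delta$, and $\Leb(G_{y})=\delta$.

If $s\in G_{y}$, then $X(s)<y\leq X(s)+h$, since otherwise $X$ would stay below
$y$ throughout $[s,s+2\delta]$. Thus each $s$ belongs to $G_{y}$ for a set of
levels of measure at most $h$. Integrating over $y$ proves (\ref{Records}).

We now take expectations. Stationarity of the increments gives $E[\Leb(G)]=\int
_{0}^{H}P(B(t)\leq\delta)\,dt$. By time reversal, $R$ is distributed as
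$\max_{[0,H]}X$. Moreover $R\leq bA(H)$, so $E[R;\mathcal{E}^{c}]$ is
negligible by the Cauchy--Schwarz inequality. Lemma \ref{LemAuto} therefore
implies
\begin{equation}
\int_{0}^{H}P(B(t)\leq\delta)\,dt\geq\frac{\delta}{h}\big(bE[Q]-2h-o(1)\big).
\label{Persist}
\end{equation}

\textit{Step 2: Coupling with the autonomous servers.} Start $\mathcal{N}$ with
nobody waiting and with $k$ residual service times that are independent copies
of $Y$. Compare it with the system that has the same initial state and the same
service times, but in which all customers are present at time $0$. The servers
of that system never stop. Each new service time is independent of the
variables that decided which server receives it. Their completion processes are
therefore independent stationary renewal processes, independent of $A(\cdot)$,
and we take them as $N_{1},\ldots,N_{k}$.

By monotonicity, $\mathcal{N}$ has at most $N(t)$ departures by time $t$. So it
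contains at least $k+A(t)-N(t)$ customers, and
\begin{equation}
I(t)>0\quad\text{implies}\quad X(t)<0. \label{IdleX}
\end{equation}
It also contains at least as many customers as the infinite-server queue with
the same initial state and input. That number, $\Pi(t)$, is the sum of a
binomial variable with parameters $k$ and $P(Y>t)$ and an independent Poisson
variable with mean $aP(Y\leq t)$. Its mean lies in $[k-m,k]$, and $m\leq
\sqrt{k}$. Chernoff's bound gives
\[
P\big(I(t)>\sqrt{k}\,L\big)\leq P\big(\Pi(t)<k-\sqrt{k}\,L\big)\leq
e^{-(L-1)^{2}/2}.
\]
By (\ref{IdleX}), for all $t\leq H$,
\[
J(t)\leq\sqrt{k}\,L\,B(t)+k\Leb\{s\leq H:I(s)>\sqrt{k}\,L\}.
\]
By Markov's inequality, the last term exceeds $\sqrt{k}\,L\delta$ with
negligible probability. Set $\ell=2\sqrt{k}\,L\delta=2\sqrt{k}\,L^{-5}$. Then,
for large $k$,
\begin{equation}
E[T_{\ell}^{\ast}]=\int_{0}^{\infty}P(J(t)\leq\ell)\,dt\geq\int_{0}
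^{H}P(B(t)\leq\delta)\,dt-k^{-1}. \label{Tlower}
\end{equation}

\textit{Step 3: Conclusion.} We have $h=o(k/m)$. So (\ref{Persist}),
(\ref{Tlower}) and $bE[Q]>k/(2m)$ give, for large $k$,
\[
mE[T_{\ell}^{\ast}]\geq\frac{k\delta}{3h}=\frac{1}{3}\sqrt{k}\,L^{-4}\geq
\ell+2m.
\]
Part iii) of Theorem \ref{ThmComp} yields $z\leq k-2m$. By (\ref{Work}),
\[
bE[Q]\leq\frac{a}{m}-m\leq\frac{a}{m}-\rho=\frac{\rho^{2}k}{m},
\]
which is a contradiction.\hfill$\Box$

\subsection{Large Spare Capacity: Reserving Servers for Long Jobs}

Part i) of Theorem \ref{ThmComp} is of no direct use here, because a very rare
and very long job can force $\eta$ to be arbitrarily small. We apply it instead
to an auxiliary queue with truncated service times and slightly fewer servers.
The servers that we withhold carry the remainders of the long jobs.

\textit{Proof of Proposition \ref{PropMany}}: Set
\[
y=k^{1/8},\qquad a_{1}=\lambda E[(S-y)^{+}],\qquad r=\lceil a_{1}
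+k^{15/32}\rceil,\qquad k^{\prime}=k-r-1.
\]
Call a customer \emph{long} if its service time exceeds $y$. By Markov's
inequality,
\begin{equation}
a_{1}=aP(Y>y)\leq k^{7/8},\qquad\lambda P(S>y)\leq2a/y^{2}\leq2k^{3/4}.
\label{Long}
\end{equation}

\textit{Step 1: The auxiliary queue.} Let $\mathcal{N}^{\prime}$ be the
M/G/$k^{\prime}$ queue with arrival rate $\lambda$ and service times
$S^{\prime}=\min(S,y)$. Its offered load is $a^{\prime}=a-a_{1}$. For large
$k$,
\[
k^{\prime}-a^{\prime}\geq m-k^{15/32}-2\geq(1-k^{-1/33})m.
\]
Take $\eta=(1-k^{-1/40})m/k$, so that $\eta y\leq k^{-1/8}$. Since $\lambda
E[S^{2}]=2a$, for large $k$,
\[
\lambda(E[e^{\eta S^{\prime}}]-1)\leq a^{\prime}\eta+a\eta^{2}e^{\eta y}\leq
k^{\prime}\eta.
\]
Put $\theta=k^{\prime}\eta$. Part i) of Theorem \ref{ThmComp} gives
$P(W^{\prime}>w)\leq e^{-\theta w}$. By the distributional form of Little's
law, $P(Q^{\prime}\geq j)\leq(1+\theta/\lambda)^{-j}$. Hence
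\begin{equation}
P(bQ^{\prime}>x)\leq e^{-\kappa x},\qquad\kappa=\frac{1}{b}\log\Big(1+\frac
{b\theta}{a}\Big)\geq\big(1-O(k^{-1/40})\big)\frac{m}{k}. \label{AuxTail}
\end{equation}
Here we used $b\leq2$, $\eta\leq k^{-1/4}$ and $k^{\prime}/a=1+O(k^{-1/8})$. By
monotonicity, both tail bounds hold at all times if $\mathcal{N}^{\prime}$
starts empty.

\textit{Step 2: A blind schedule.} We claim that, uniformly in $x\geq0$,
\begin{equation}
P(bQ>x)\leq e^{-\kappa x}+O(k^{-7}). \label{Tail}
\end{equation}
Start $\mathcal{N}$ in steady state, and let $u_{1}=k^{13}$ and $u_{2}=k^{21}$.
Start $\mathcal{N}^{\prime}$ empty at time $u_{1}$ and feed it the customers
who arrive after that time. Consider the following schedule.

\begin{itemize}
\item From time $u_{1}$ on, server $1$ serves the customers who arrived in
$(0,u_{1}]$.

\item Every later customer starts on one of the servers $2,\ldots,k$, at the
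time at which it starts in $\mathcal{N}^{\prime}$.

\item If an instruction cannot be carried out, no further customers are started.
\end{itemize}

The schedule is blind, since a starting time in $\mathcal{N}^{\prime}$ depends
only on the arrival times and on the service times of earlier customers.

Call a customer of $\mathcal{N}^{\prime}$ with starting time $\beta$ and
untruncated service time $S$ \emph{old} during $[\beta+y,\beta+S)$. A customer
who occupies one of the servers $2,\ldots,k$ is either old or in service in
$\mathcal{N}^{\prime}$. Consider three exceptional events:

\begin{enumerate}[a)]
\item $V(0)>u_{1}$;

\item the work that arrives in $(0,u_{1}]$ exceeds $u_{2}-u_{1}$;

\item more than $r$ customers are old at some time up to $u_{2}$.
\end{enumerate}

Outside these events all instructions up to time $u_{2}$ can be carried out,
because $k^{\prime}+r=k-1$. Moreover, everybody who arrived by time $u_{1}$ has
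left by time $u_{2}$. The number waiting under the schedule is then
$Q^{\prime}(u_{2})$. By Lemma \ref{LemBlind} and (\ref{AuxTail}), it suffices
to show that each exceptional event has probability $O(k^{-7})$.

Lemma \ref{LemAuto} gives $E[V]=bE[Q]+a\leq2k^{6}$, so Markov's inequality
settles a). It also settles b), since the work in question has mean at most
$k^{14}$.

For c), let $w_{0}=k^{-2/5}$. By (\ref{Long}), the expected number of long
customers who arrive by time $u_{2}$ and wait more than $w_{0}$ in
$\mathcal{N}^{\prime}$ is at most $2k^{3/4}u_{2}e^{-\theta w_{0}}$. This is
negligible, because $\theta\geq m/3$. If there is no such customer, the number
of old customers at a time $u\leq u_{2}$ is at most
\[
Z(u)=\#\{n:S_{n}>y,\ t_{n}+y\leq u<t_{n}+S_{n}+w_{0}\},
\]
where $t_{n}>u_{1}$ are the arrival times. The variable $Z(u)$ is Poisson, with
mean at most $\mu=a_{1}+2k^{3/4}w_{0}$. The process $Z(\cdot)$ increases only
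at the times $t_{n}+y$ of long customers. By the Mecke formula for Poisson
processes,
\[
P\Big(\max_{u\leq u_{2}}Z(u)>r\Big)\leq2k^{3/4}u_{2}\,P(\mathrm{Poisson}
(\mu)\geq r).
\]
For large $k$ we have $\mu\leq2k^{7/8}$ and $r-\mu\geq k^{15/32}/2$. So the
Poisson tail is at most $\exp(-c_{0}k^{1/16})$ for an absolute $c_{0}>0$. This
proves (\ref{Tail}).

\textit{Step 3: Conclusion.} Lemma \ref{LemWork} gives $P(bQ>x)\leq p$.
Combining this with (\ref{Tail}) and Lemma \ref{LemAuto}, we obtain
\[
bE[Q]\leq\int_{0}^{k^{6}}\big(\min(p,e^{-\kappa x})+O(k^{-7}
)\big)\,dx+o(1)\leq\frac{p}{\kappa}\Big(1+\log\frac{1}{p}\Big)+o(1).
\]
The proposition follows from the lower bound on $\kappa$ in
(\ref{AuxTail}).\hfill$\Box$

\section{Appendix: Remaining Proofs}

\subsection{Proofs of the Technical Lemmas}

\textit{Proof of Lemma \ref{LemProduct}}: Put $F(y)=E[e^{\eta S};S>y]$ and
$d=\eta/(\varphi-1)$. Then $F(0)=\varphi$ and $\gamma(y)=de^{-\eta y}F(y)$.
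Write $|\bx|=\sum_{j}x_{j}$. After a uniformly random permutation of its
coordinates, $\bx^{U}$ has density $k\eta\,\pi(\bx)$ on $(0,\infty)^{k}$, where
\[
\pi(\bx)=\frac{d^{k-1}}{k}e^{-\eta|\bx|}\prod_{j\neq i}F(x_{j}-x_{i})
\quad\text{if }x_{i}\text{ is the smallest coordinate.}
\]

An arrival with service time $s$ leads to $\bx$ from the state in which $x_{i}$
is replaced by $w=x_{i}-s$, provided that $0<w<\min_{j}x_{j}$. The image of
$\pi$ under an arrival therefore has density
\[
\frac{d^{k-1}}{k}e^{-\eta|\bx|}\sum_{i=1}^{k}E\Big[e^{\eta S}\prod_{j\neq
i}F(x_{j}-x_{i}+S);\ 0<x_{i}-S<\min_{j}x_{j}\Big].
\]
The function $w\mapsto F(x_{i}-w)$ is non-decreasing. Its Stieltjes measure is
the image of $e^{\eta s}P(S\in ds)$ under $s\mapsto x_{i}-s$. For almost every
$\bx$, no two of these $k$ functions have a common discontinuity. By the
product rule, the sum above is then the increment of $w\mapsto\prod_{j}
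F(x_{j}-w)$ over the interval $(0,\min_{j}x_{j})$. So the image density equals
\[
\varphi\,\pi(\bx)-\frac{1}{kd}\prod_{j=1}^{k}\gamma(x_{j})
\]
almost everywhere. Since $\lambda/(kd)=\lambda(\varphi-1)/(k\eta)=q$, it
follows that
\[
\frac{\lambda}{k\eta}E[\mathcal{A}f(\bx^{U})-f(\bx^{U})]=qE[f(\bx^{U}
)]-qE[f(\bx^{1})].
\]
Integration by parts in $U$ gives
\[
-\frac{1}{k\eta}E[\partial f(\bx^{U})]=E[f(\bx^{0})]-E[f(\bx^{U})].
\]
The sum of the last two identities is (\ref{Product}).\hfill$\Box$

\medskip

\textit{Proof of Lemma \ref{LemAuto}}: Let $M(s)$ be the expected number of
points in $[0,s]$ of a renewal process with gaps distributed as $S$ and a point
at $0$. Lorden's inequality \cite{Lorden} states that $M(s)\leq s/b+E[S^{2}
]/b^{2}$, which equals $(s+2)/b$. For a stationary renewal process,
$E[N_{i}(t)]=t/b$ and $E[N_{i}(t)^{2}]=b^{-1}\int_{0}^{t}(2M(s)-1)\,ds$. Hence
the variables $t-bN_{i}(t)$ are centered, are bounded above by $t$, and have
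variance at most $4t$. The process $bA(\cdot)$ has jumps of size $b\leq2$ and
variance at most $2k$ per unit of time.

Let $D$ be $b$ times the number of arrivals in an interval of length
$t^{\prime}$, minus $b$ times the increment of $N$ over an interval of length
$t$. Bennett's inequality \cite[Theorem 2.9]{BLM} and the Poisson moment
generating function give, for $u>0$ and $v=\max(t,2)$,
\begin{equation}
\log E[e^{uD}]\leq u(at^{\prime}-kt)+(2kt^{\prime}+4kt)\,\frac{e^{uv}
-1-uv}{v^{2}}. \label{Bennett}
\end{equation}

i) For $t\geq H$ let $t^{\prime}=(1+1/(8k))t$. On $[t,t^{\prime}]$ the process
$X$ is at most $D=bA(t^{\prime})-bN(t)$. Since $m\geq2$, we have $at^{\prime
}-kt\leq-15t/8$. Also $2kt^{\prime}+4kt\leq7kt$. With $u=t^{-1}\log(t/k)$,
inequality (\ref{Bennett}) gives
\[
E[D^{+}]\leq u^{-1}E[e^{uD}]\leq e^{7}\,t\,(k/t)^{15/8}.
\]
Summing over $t=H(1+1/(8k))^{j}$, $j\geq0$, we obtain
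\[
E\Big[\sup_{t\geq H}X(t)^{+}\Big]=O\big(k^{23/8}H^{-7/8}\big)=O(k^{-5/8}).
\]
The first assertion now follows from (\ref{GG}). For the second, note that
$\max_{[0,H]}X\leq bA(H)$. This variable has mean at most $k^{5}$ and variance
at most $2k^{5}$, so
\[
E[(bA(H)-k^{6})^{+}]\leq\frac{2k^{5}}{k^{6}-k^{5}}=o(1).
\]

ii) Enclose $(s,t]$ in a shortest interval whose endpoints are multiples of
$1/k$. For large $k$ its length is at most $3\delta$. Removing $1/k$ from each
end leaves a possibly empty interval contained in $(s,t]$. So $X(t)-X(s)\leq
D$, where $D$ counts arrivals over the outer interval and completions over the
inner one. We have $E[D]\leq2$, and (\ref{Bennett}) gives
\[
\log E[e^{uD}]\leq2u+18k\delta u^{2}\quad\text{for }0<u\leq1/2.
\]
Taking $u=h/(36k\delta)$, which tends to zero, we get
\[
P(D>h)\leq\exp\Big(1-\frac{h^{2}}{72k\delta}\Big)=\exp\Big(1-\frac{L^{2}}
{72}\Big).
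\]
There are at most $(kH+1)^{2}$ outer intervals, so a union bound completes the
proof.\hfill$\Box$

\subsection{Assembling the Cases and Proof of Theorem \ref{ThmMain}
\label{SecProofMain}}

As explained in Section \ref{SecModel}, it is enough to treat bounded service
times. Note that the condition $1/2<\rho\leq1-2/k$ is preserved when $S$ is
replaced by $\min(S,n)$ with $n$ large.

i) Lemma \ref{LemWork} and part ii) of Theorem \ref{ThmComp} give
\[
bE[Q]\leq\frac{a}{m}-a+k-1=\frac{k}{m}+m-2,
\]
which is (\ref{Explicit}).

ii) Part i) covers $m\leq2$, and Proposition \ref{PropFew} gives (\ref{PK}) for
$2\leq m\leq\sqrt{k}\,L^{-5}$.

Suppose that $\sqrt{k}\,L^{-5}\leq m\leq k^{3/4}$. Then $1-p\geq L^{-10}/2$.
Since $p(1+\log(1/p))\leq1-(1-p)^{2}/2$ and $k/m\geq k^{1/4}$, Proposition
\ref{PropMany} gives
\[
bE[Q]\leq\frac{k}{m}\Big(1-\frac{L^{-20}}{8}+O(k^{-1/40})\Big).
\]
As $\rho^{2}\geq1-2k^{-1/4}$, this implies (\ref{PK}) for large $k$.

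Suppose finally that $m>k^{3/4}$. Raise the arrival rate until the spare
capacity equals $k^{3/4}$, which can only increase $E[W]$. For the new queue
$p\leq k^{-1/2}$, so Proposition \ref{PropMany} shows that its mean wait is
$o(1/k)$. For the original queue we conclude that $bE[Q]=aE[W]\leq\rho/2$ when
$k$ is large. This implies (\ref{Kingman}), and it implies (\ref{PK}) if
$\rho>1/2$. All the estimates are uniform in $\lambda$ and in the law of $S$,
so a single $k_{0}$ serves for all queues.

iii) Let $\rho\geq1-2/k_{0}$. If $k\geq k_{0}$ we use part ii). Otherwise
$m\leq2$ and we use part i). Next, $kW\leq V$ and $E[V]=aE[W]+a$ imply
$bE[Q]=aE[W]\leq a^{2}/m$, which is at most $k/m$ when $\rho\leq k^{-1/2}$.
Lastly, if $k\leq4$ then $k^{-1/2}\geq1-2/k$, so every load is
covered.\hfill$\Box$

\end{document}
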